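# A characterization of operator Lipschitz functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient real-variable condition for a function to be operator Lipschitz. More generally, we compute the commutator Lipschitz norm on any closed subset of the plane, up to absolute constants. The main step is a two-sided geometric formula for the trace norm of an arbitrary weighted Loewner matrix. As applications, every smooth function of an operator Lipschitz divided difference is a Schur multiplier, the inverse function theorem holds for operator Lipschitz functions, and the logarithm in the Aleksandrov–Peller estimate for Lipschitz functions is sharp.

## 1. Introduction

If $f^{(n)}$ is bounded, the Schur multiplier of the divided difference $f^{[n]}$ is bounded into the Schatten class $S_p$ for $1<p<\infty$ [PS, PSS]. Caspers and Reimann [CR] showed that the best constant has order $p^{n+1}/(p-1)$. It blows up at both endpoints, which is where the original question of the subject lies. That question goes back to M. G. Krein: for which $f$ does
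$$\|f(A)-f(B)\|\le C\|A-B\|$$
hold for all self-adjoint $A,B$? Such functions are called *operator Lipschitz*. They are also exactly the functions that are Lipschitz in the trace norm, and those for which the Lifshits–Krein trace formula always holds [Pe16].

To my knowledge, the best previous results are the following; see the survey [AP16].

- Lipschitz continuity is not sufficient (Farforovskaya, McIntosh, Kato), and differentiability is necessary (Johnson–Williams).
- Peller [Pe85] proved that membership in the Besov class $B^1_{\infty,1}$ is sufficient. He also found necessary conditions of Besov and Carleson type. Arazy, Barton and Friedman [ABF], and later Aleksandrov, found weaker sufficient conditions. The necessary and the sufficient conditions do not match.
- The weak type $(1,1)$ estimate holds for every Lipschitz function [CPSZ], and for all Hörmander–Mikhlin–Schur multipliers [Ti].
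- The known exact criteria are operator-theoretic: $f^{[1]}$ must be a Schur multiplier or, equivalently, factor through a Hilbert space.

### The criterion

A *ring* with centre $a\in\mathbb C$ is a disc $\{|z-a|<R\}$ or an annulus $\{r<|z-a|<R\}$ with $R\ge 2r$. We allow $r=0$ and $R=\infty$. For a ring $A$, the set $\lambda A$ is obtained by replacing $r,R$ with $r/\lambda,\lambda R$.

A *Loewner kernel* on a subset of $\mathbb C$ is a function $K$ satisfying $(x-y)K(x,y)=f(x)-f(y)$ for some $f$. Thus $K=f^{[1]}$, with arbitrary diagonal values. Let $\mu$ be a positive measure with finite support $X$. For a ring $A$, put
$$\delta(A)=\inf_{\beta,\gamma\in\mathbb C,\ b\notin A\cap X}\left(\iint_{A\times A}\Big|K(x,y)-\beta-\frac{\gamma}{(x-b)(y-b)}\Big|^2d\mu(x)\,d\mu(y)\right)^{1/2}.$$
This is the mean-square error, measured on difference quotients, of approximating $f$ on $A$ by a Joukowski map $\beta z-\gamma/(z-b)$. We call the approximating kernels *Joukowski kernels*. Define
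$$\sigma_n=\sup\Big\{\min_{i\le n}\delta(A_i):\ 2A_1,\dots,2A_n\text{ pairwise disjoint}\Big\},\qquad \mathcal E(K,\mu)=\sum_{n\ge1}\sigma_n .$$

For a closed set $\Lambda\subset\mathbb C$, let $\|f\|_{\mathrm{CL}(\Lambda)}$ be the best constant in
$$\|f(N_1)V-Vf(N_2)\|\le C\|N_1V-VN_2\|,$$
for bounded $V$ and normal $N_1,N_2$ with spectra in $\Lambda$. For $\Lambda\subset\mathbb R$, and for the unit circle, this is the operator Lipschitz constant [AP16].

**Theorem A.** *Let $f$ be Lipschitz on a closed set $\Lambda\subset\mathbb C$. Give $f^{[1]}$ any diagonal values of modulus at most $\operatorname{Lip}(f)$. Then, with absolute constants,*
$$\|f\|_{\mathrm{CL}(\Lambda)}\asymp \operatorname{Lip}(f)+\sup_\mu\mathcal E(f^{[1]},\mu),$$
*where $\mu$ ranges over the finitely supported probability measures on $\Lambda$. In particular, a Lipschitz function on $\mathbb R$ is operator Lipschitz if and only if this supremum is finite.*

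Every Lipschitz function satisfies $\sigma_n\le\operatorname{Lip}(f)/n$. The criterion asks for a uniformly summable improvement of this trivial bound. It involves only sizes of local approximation errors. It retains a supremum over measures, and we do not identify the class with a classical smoothness space.

Theorem A follows from an analogue, for arbitrary weights, of Peller's trace class criterion for Hankel operators [Pe80].

**Theorem B.** *Every Loewner kernel $K$, viewed as an integral operator on $L^2(\mu)$, satisfies*
$$\|K\|_{S_1}\asymp\|K\|_{S_2}+\mathcal E(K,\mu),$$
*with absolute constants.*

*Proof of Theorem A from Theorem B.* Let $\|K\|_{\mathfrak M}$ be the Schur multiplier norm, taken as a supremum over finite index sets. If $f^{[1]}$ has zero diagonal, then $\|f\|_{\rm CL}\le\|f^{[1]}\|_{\mathfrak M}\le2\|f\|_{\rm CL}$ [AP16, §3.3]. The permitted diagonal values change this norm by at most $\operatorname{Lip}(f)$.

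By duality and convexity, $\|K\|_{\mathfrak M}$ is the supremum of the trace norms of the matrices $(\xi_xK(x,y)\eta_y)$ over unit vectors $\xi,\eta$. Taking $\mu=(|\xi|^2+|\eta|^2)/2$ gives
$$\sup_\mu\|K\|_{S_1(L^2(\mu))}\le\|K\|_{\mathfrak M}\le2\sup_\mu\|K\|_{S_1(L^2(\mu))}.\tag{1}$$
Finally, $\|f^{[1]}\|_{S_2}\le\operatorname{Lip}(f)\le\|f\|_{\rm CL}$. ∎

### Applications

The algebra of Schur multipliers is not inverse-closed, by the Wiener–Pitt phenomenon. Divided differences behave much better.

**Theorem C.**

1. *If $f\in\mathrm{CL}(\Lambda)$, then $\Phi\circ f^{[1]}$ is a Schur multiplier for every $C^\infty$ function $\Phi:\mathbb C\to\mathbb C$.*
2. *If $f\in\mathrm{CL}(\Lambda)$ is bi-Lipschitz, then $f^{-1}\in\mathrm{CL}(f(\Lambda))$. In particular, a real operator Lipschitz function on $\mathbb R$ with $\inf f'>0$ satisfies $\|A-B\|\le C\|f(A)-f(B)\|$.*
3. *A real Lipschitz function on $\mathbb R$ is operator Lipschitz if and only if its graph $\Gamma$ is a Fuglede set, that is, $\bar z\in\mathrm{CL}(\Gamma)$.*

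For bounded Lipschitz $f$ and small $s$, Aleksandrov and Peller proved that $\|A-B\|\le s$ implies $\|f(A)-f(B)\|\le C_f\,s\log(1/s)$. They constructed an example with lower bound $s\sqrt{\log(1/s)}$ and left sharpness open [AP11].

**Theorem D.** *There are a bounded Lipschitz function $f$ and $c>0$ such that, for every small $s>0$, some Hermitian matrices satisfy $\|A-B\|\le s$ and $\|f(A)-f(B)\|\ge cs\log(1/s)$.*

We also obtain the endpoint criterion in second order, the case of Koplienko's trace formula. Boundedness of $f''$ does not suffice there [CLPST].

**Corollary E.** *For $f\in C^2(\mathbb R)$, the supremum over finite index sets of the norm of the bilinear Schur multiplier $T_{f^{[2]}}:S_2\times S_2\to S_1$ is comparable to*
$$\|f''\|_\infty+\sup_{y,\mu}\mathcal E\big(f^{[2]}(\cdot,y,\cdot),\mu\big).$$

Indeed, on a finite index set this norm equals $\max_y\|f^{[2]}(\cdot,y,\cdot)\|_{\mathfrak M}$ [CLPST]. Each of these kernels is a Loewner kernel, so (1) and Theorem B apply. Orders $n\ge3$ are not treated here.

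### Method

The upper bound in Theorem B comes from a multiscale decomposition (§3). The lower bound rests on a rigidity statement: a Loewner kernel of almost low rank is locally close to the kernel of a Möbius map (§4). We iterate this statement in §5.

Decomposing a measure into annuli is an idea of Korevaar and of Grigor'yan, Netrusov and Yau [GNY]. Lemma 1 is the standard greedy piercing argument. Lemma 4 is the standard displacement-rank estimate; compare [BT]. The localization in §5 is modelled on Dirichlet–Neumann bracketing.

## 2. Geometry of rings

Implicit constants are absolute unless stated otherwise. A subset of $\mathbb C$ used as the domain of a kernel stands for its intersection with $X$. We use the following notation.

- $(u\otimes v)(x,y)=u(x)v(y)$, and $\|u\|$ is the $L^2(\mu)$ norm.
- $\|Q\|_p$ is the Schatten norm of a kernel, and $\|Q\|_{S\times S'}$ is its $L^2$ norm on $S\times S'$.
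- $e_n(Q)$ is the $S_2$ distance from $Q$ to the kernels of rank at most $n$.
- A ring is *$Z$-free* if it is disjoint from $Z$.
- $\mathcal P(t)=\#\{n:\sigma_n>t\}$, so that $\mathcal E=\int_0^\infty\mathcal P(t)\,dt$.

If $Q=\sum s_i\,u_i\otimes v_i$ is a singular value decomposition, then $h^2=\sum s_i(|u_i|^2+|v_i|^2)$ satisfies
$$|Q|\le h\otimes h,\qquad \|h\|^2=2\|Q\|_1.\tag{2}$$

**Lemma 1.** *(a) For $t>0$ there is a set $Z$ with $|Z|\lesssim\mathcal P(t)$ such that $\delta(A)\le t$ whenever $2A$ is $Z$-free.*

*(b) For a measure $\nu$ on $X$ and $\tau>0$, there is a set $Z$ with $|Z|\lesssim\nu(X)/\tau$ such that $\nu(A)\le\tau$ for every $Z$-free ring $A$.*

*Proof.* Consider a family of bounded rings whose outer radii are bounded below, and in which at most $n$ members can be pairwise disjoint. We show that $O(n)$ points meet all members.

Choose a member $A_1$ whose outer radius $R_1$ is less than twice the infimum. Delete all members meeting $A_1$, and repeat. This stops after at most $n$ steps. A ring deleted at step $i$ has outer radius greater than $R_i/2$. Each of its points therefore lies in a disc of diameter $R_i/4$ contained in the ring. So the ring contains one of the $O(1)$ points of a square grid of mesh $R_i/8$ within distance $2R_i$ of the centre of $A_i$.

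In both parts it suffices to consider bounded rings, since $X$ is finite. For (a), use the family $\{2A:\delta(A)>t\}$. Each member contains two points of $X$, so the radii are bounded below. For (b), first put the atoms of mass greater than $\tau$ into $Z$. Then use the rings of mass greater than $\tau$ that avoid these atoms. ∎

We say that $Z$ *resolves $w$ to precision $\varepsilon$* if, on every $Z$-free ring $A$, either $|w|>2$ throughout or $\operatorname{diam}w(A)\le\varepsilon$.

**Lemma 2.** *For $0<\varepsilon<1$, every Möbius map or constant $w$ is resolved to precision $\varepsilon$ by a set of $O(\varepsilon^{-2})$ points.*

*Proof.* Constants need no points. Otherwise let $Z$ be the preimage in $\mathbb C$ of a $c\varepsilon$-net of the Riemann sphere. A bounded $Z$-free disc is mapped to a spherical cap missing the net, so the cap has radius at most $c\varepsilon$.

Any two points of a ring are joined by a chain of at most six overlapping bounded discs inside it. For an annulus, make $R$ finite and use discs whose diameters are radial segments, at angles at most $\pi/5$ apart. Hence $w(A)$ has spherical diameter at most $12c\varepsilon$. Take $c$ small. ∎

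**Lemma 3.** *There is an absolute constant $C_0\ge1$ with the following property. For every finite $Z\subset\mathbb C$ there are a family $\mathcal H(Z)$ of at most $C_0(|Z|+1)$ rings, and a set $Z'\supset Z$ with $|Z'|\le C_0|Z|$, such that:*

*(a) the rings $H\in\mathcal H(Z)$ cover $\mathbb C\setminus Z$;*

*(b) the rings $4H$ are $Z$-free, and each point lies in at most $C_0$ of them;*

*(c) every $Z'$-free ring is contained in some $H\in\mathcal H(Z)$.*

*Proof.* If $Z=\emptyset$, take $\mathcal H=\{\mathbb C\}$ and $Z'=\emptyset$. Otherwise put $d(z)=\operatorname{dist}(z,Z)$, and write $B(z,\rho)$ for open discs.

*Annuli.* For nonempty $Y\subset Z$, let $r_Y=\operatorname{diam}Y$ and $R_Y=\operatorname{dist}(Y,Z\setminus Y)\in(0,\infty]$. Call $Y$ a *cluster* if $R_Y>2^{10}r_Y$. Two clusters that intersect are nested, so there are at most $2|Z|$ clusters. For each one choose $a_Y\in Y$ and take the ring
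$$H_Y=\{16r_Y<|z-a_Y|<R_Y/16\}.$$
Let $z\in4H_Y$ and $\rho=|z-a_Y|$. The points of $Y$ have distance between $3\rho/4$ and $5\rho/4$ from $z$. The other points of $Z$ have distance greater than $3\rho$. Thus $Y=Z\cap B(z,2d(z))$. So the rings $4H_Y$ are $Z$-free and pairwise disjoint.

*Discs.* Let $\Theta$ be the complement of $Z\cup\bigcup_Y\frac12H_Y$. If $z\in\Theta$ and $d=d(z)$, then
$$\operatorname{diam}\big(Z\cap B(z,40d)\big)\ge d/32.\tag{3}$$
Otherwise this set $Y$ would have $r_Y<d/32$ and $R_Y>38d$, so it would be a cluster with $z\in\frac12H_Y$.

For $j\in\mathbb Z$, choose a maximal $2^{j-4}$-separated subset $\Theta_j$ of $\{z\in\Theta:2^j\le d(z)<2^{j+1}\}$. Add the discs $B(z,2^{j-3})$, $z\in\Theta_j$, to the family. On their quadruples we have $d\asymp2^j$, which gives (b). The sets $\frac12H$ now cover $\mathbb C\setminus Z$, which gives (a).

To count the discs, let $V_j=Z$ for very negative $j$, and let $V_{j+1}$ be a maximal $2^{j+1}$-separated subset of $V_j$. Every point of $Z$ is within $2^{j+1}$ of $V_j$. By (3), each $z\in\Theta_j$ has two distinct points of $V_{j-8}$ within distance $81\cdot2^j$. They cannot both belong to $V_{j+8}$. Hence $|\Theta_j|\lesssim|V_{j-8}\setminus V_{j+8}|$, and $\sum_j|\Theta_j|\lesssim|Z|$.

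*The set $Z'$.* For each ring of the family, resolve $(z-a)/r$ and $(z-a)/R$ to precision $1/4$, omitting radii equal to $0$ or $\infty$. Add these points to $Z$. A $Z'$-free ring meets some $\frac12H$, and is then contained in $H$. When $r=0$, this uses that the centre belongs to $Z$. ∎

## 3. The upper bound in Theorem B

**Lemma 4.** *Let $Q$ be the restriction of a Loewner kernel to $H\times S$, where $H$ is a ring and $S\cap2H=\emptyset$. Then $e_{4j}(Q)\le2^{-j}\|Q\|_2$ for all $j\ge0$. Consequently $\|Q\|_1\le8\|Q\|_2$.*

*Proof.* On the part of $S$ where $|y-a|\le r/2$, put $q=(y-a)/(x-a)$, so $|q|\le1/2$. The kernel
$$(1-q)Q=\frac{f(x)-f(y)}{x-a}$$
has rank at most $2$. Hence $Q-q^jQ=\sum_{i<j}q^i(1-q)Q$ has rank at most $2j$. On the part where $|y-a|\ge2R$, exchange the roles of $x$ and $y$. ∎

Let $K$ be a Loewner kernel with $\|K\|_2\le1$. Fix $0<\kappa\le1/2$ and put $t_k=\kappa^k$. A *tower* for $K$ consists of the following data.

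- Finite sets $Z_k$ with $Z_0=\emptyset$ and $Z_{k+1}\supset Z_k'$. We write $\mathcal H_k=\mathcal H(Z_k)$ and regard rings at different levels as distinct.
- For each $H\in\mathcal H_k$ with $k\ge1$, a parent $\hat H\in\mathcal H_{k-1}$ containing $2H$. One exists by Lemma 3.
- For each $H\in\mathcal H_k$, a Loewner kernel $K_H$ on $2H$ with $\|K_H\|_2\le t_k$. At level $0$ it is $K$. At later levels, $D_H=K_{\hat H}-K_H$ has rank at most $3$ on $2H\times2H$.

Put $T_H=K_H1_{H\times2H}$, and for $k\ge1$ put
$$\Delta_H=K_{\hat H}1_{H\times(2\hat H\setminus2H)}+D_H1_{H\times2H}.$$
By Lemma 4 and the rank bound, both terms have trace norm $O(t_{k-1})$, and
$$e_{4j+3}(\Delta_H)\le2^{-j}t_{k-1}.\tag{4}$$
Let $H=H_k\subset\dots\subset H_0$ be the chain of ancestors of $H$. Since $\Delta_H=T_{\hat H}-T_H$ on the rows in $H$, telescoping gives
$$K(x,\cdot)=T_H(x,\cdot)+\sum_{i=1}^k\Delta_{H_i}(x,\cdot)\qquad(x\in H).\tag{5}$$

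Every tower satisfies
$$\|K\|_1\lesssim\sum_{k\ge1}t_{k-1}(|Z_k|+1).\tag{6}$$
To see this, fix a large $k_0$. For $x\in X$, let $k(x)$ be the largest $k\le k_0$ with $x\notin Z_k$. Apply (5) with a ring of $\mathcal H_{k(x)}$ containing $x$. This writes $K$ as a sum of the kernels $\Delta_H$, each restricted to a set of rows, plus one row of norm at most $t_{k(x)}$ for each $x$. Moreover,
$$\sum_xt_{k(x)}\le\sum_kt_k|Z_{k+1}|+|X|t_{k_0}.$$
Letting $k_0\to\infty$ proves (6).

Now normalize $\|K\|_2=1$ and take $\kappa=1/(2C_0)$. Form $Z_k$ by adding to $Z_{k-1}'$ the set from Lemma 1(a) for $t=t_k/2$. For $H\in\mathcal H_k$, the ring $4H$ is $Z_k$-free. So some Joukowski kernel $L_H$ satisfies $\|K-L_H\|_{2H\times2H}\le t_k$. With $L_H=0$ at level $0$, the kernels $K_H=K-L_H$ form a tower. We have
$$t_k|Z_k|\le\tfrac12t_{k-1}|Z_{k-1}|+Ct_k\mathcal P(t_k/2).$$
Summing and using (6) gives $\|K\|_1\lesssim1+\mathcal E(K,\mu)$. ∎

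## 4. Loewner kernels of almost low rank

A *Möbius kernel* is a kernel $\psi\otimes\psi$, where $\psi=c$ or $\psi=c/(z-b)$, and $b$ is not one of the points on which the kernel is defined. It is a Loewner kernel of rank at most one.

**Lemma 5.** *Let $K$ be a Loewner kernel on $X$, and let $\psi\neq0$ be as above. Let $P$ be the orthogonal projection onto $\psi^\perp$, and put $M=(P\otimes P)K$. For $0<\varepsilon<1$ there are a set $Z$ and a function $h\ge0$ with*
$$|Z|\lesssim\varepsilon^{-4},\qquad \|h\|^2\lesssim\varepsilon\|K\|_2+\varepsilon^{-1}\|M\|_2,$$
*such that, for each $Z$-free ring $A$, some Möbius kernel $L$ satisfies $|K-L|\le h\otimes h+|M|$ on $A\times A$.*

*Proof.* Assume $K\neq0$ and normalize $\|\psi\|=1$. Replace $K$ by $K/(\psi\otimes\psi)$ and $\mu$ by $|\psi|^2\mu$. The new kernel is Loewner in the coordinate $\zeta=z$ or $\zeta=1/(z-b)$, respectively. So we may work with $\psi=1$ and a probability measure, and look for constant $L$. Affine functions of $\zeta$ are Möbius or constant in $z$, so Lemma 2 applies to them.

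Since $K$ is symmetric,
$$K(x,y)=\alpha(x)+\alpha(y)+M(x,y),\qquad\|\alpha\|\le\|K\|_2.$$
Choose $u\in X$ with $\|M(\cdot,u)\|\le\|M\|_2$. Let $d$ be the largest number with $\mu\{|\zeta-\zeta(u)|\ge d\}\ge\varepsilon^2$.

Suppose first that $d>0$. Choose $v$ in this set with $\|M(\cdot,v)\|\le\|M\|_2/\varepsilon$, and put
$$w=\frac{\zeta-\zeta(u)}{\zeta(v)-\zeta(u)}.$$
Then $\mu\{|w|>1\}<\varepsilon^2$. The Loewner relation gives
$$w(x)K(x,u)+(1-w(x))K(x,v)=K(u,v).$$
Hence $\alpha=\ell-wM(\cdot,u)-(1-w)M(\cdot,v)$, where $\ell$ is affine in $\zeta$. On $\{|w|\le2\}$ we obtain
$$|\alpha-\ell|\le\xi:=2|M(\cdot,u)|+3|M(\cdot,v)|,\qquad\|\xi\|\le5\|M\|_2/\varepsilon.$$
Put $s=\|K\|_2+\|\xi\|$ and $Y=\{|w|>1\}\cup\{|\ell|>s/\varepsilon\}$. Chebyshev's inequality gives $\mu(Y)\le2\varepsilon^2$.

Let $Z$ resolve $w$ and $\varepsilon\ell/s$ to precision $\varepsilon^2$, and let $A$ be a $Z$-free ring. There are two cases.

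- If $A\cap X\subset Y$, then $|K-M|\le|\alpha|\otimes1_Y+1_Y\otimes|\alpha|$ on $A\times A$.
- Otherwise $|w|\le2$ and $|\ell-c|\le\varepsilon s$ on $A$, for some constant $c$. Then $|K-M-2c|\le(\xi+\varepsilon s)\otimes1+1\otimes(\xi+\varepsilon s)$ on $A\times A$.

If $d=0$, take $Z=\{u\}$ and $Y=X\setminus\{u\}$. Then $\mu(Y)<\varepsilon^2$, and only the first case occurs.

For nonzero $p,q\ge0$, the function $h=\lambda p+q/\lambda$ satisfies $p\otimes q+q\otimes p\le h\otimes h$. A suitable $\lambda$ gives $\|h\|^2\le4\|p\|\|q\|$. Apply this in each case and add the resulting functions. ∎

**Proposition 6.** *Let $N\ge2$ be an integer and $\kappa=N^{-50}$. Let $K$ be a Loewner kernel with $\|K\|_2\le1$ and $e_N(K)\le\kappa^2$. Then there is a set $Z$ with*
$$|Z|\lesssim N^{-1/2}\kappa^{-1}$$
*such that, for each $Z$-free ring $A$, some Möbius kernel $L$ satisfies $\|K-L\|_{A\times A}\le\kappa$.*

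Without the Loewner structure, (2) and Lemma 1(b) would give $N^{1/2}\kappa^{-1}$ points. The lower bound in Theorem B depends on the negative power of $N$.

*Proof.* Put $\theta=N^{-2}$. Write $K=F+E$, where $\operatorname{rank}F\le N$, $\|F\|_2\le1$ and $\|E\|_2\le\kappa^2$. By (2), $|F|\le h\otimes h$, and $\nu=h^2\mu$ has mass at most $2\sqrt N$.

*Step 1: near pairs.* By Lemma 1(b), there is a set $Z_0$ of $O(N^5)$ points such that $\nu(A)\le\theta^2/\sqrt N$ for all $Z_0$-free rings. Let
$$\mathcal N=\bigcup_{H\in\mathcal H(Z_0)}H\times2H.$$
Bounded overlap gives $\|F1_{\mathcal N}\|_2^2\le\sum_H\nu(H)\nu(2H)\lesssim\theta^2$. Therefore
$$\|K1_{\mathcal N}\|_2\lesssim\theta.\tag{7}$$

*Step 2: far pairs.* There is a list of $m$ pairs $(b,\rho)$, with $1\le m\lesssim N^9$, that has the following property. If $x\in X\setminus Z_0$, $y\in X$ and $(x,y)\notin\mathcal N$, then for some listed pair one of $x,y$ is within $\theta\rho/2$ of $b$, and the other is at distance at least $2\rho$ from $b$.

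Indeed, $x$ lies in some $H\in\mathcal H(Z_0)$, and $y\notin2H$. To handle $|y-a|\le r/2$, take $\rho=r/4$ and let $b$ range over a $\theta\rho/2$-net of that disc. If $r=0$, take $b=a$ and $\rho$ sufficiently small. To handle $|y-a|\ge2R$, take $\rho=R/2$ and a $\theta\rho/2$-net of $B(a,R)$. Each $H$ contributes $O(\theta^{-2})$ pairs.

For a listed pair, put $S^{\rm out}=\{|z-b|>\rho\}$ and $S^{\rm in}=\{|z-b|<\theta\rho\}$. Ignore the pair if either set misses $X$. On $S^{\rm out}\times S^{\rm in}$, the kernel
$$K'(x,y)=\frac{f(x)-f(y)}{x-b}$$
satisfies $|K'-K|\le\theta|K|$.

Let $\phi^{\rm in}$ and $\phi^{\rm out}$ be the $L^2(\mu)$-normalizations of $1_{S^{\rm in}}$ and $1_{S^{\rm out}}/(z-b)$. After subtracting from $f$ its mean on $S^{\rm in}$, the two terms of $K'$ are orthogonal. Thus
$$K'=\xi\otimes\phi^{\rm in}+\phi^{\rm out}\otimes\xi',\qquad\|\xi\|,\|\xi'\|\le2.\tag{8}$$
Enumerate all these normalized functions as $\phi_i=1_{S_i}\psi_i$. There are at most $2m$ of them, and each $\psi_i$ has the form $c$ or $c/(z-b)$.

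*Step 3: one function on each ring.* Enlarge $Z_0$ to a set $Z_1$ that resolves

- the maps $(z-b)/\rho$ and $(z-b)/(\theta\rho)$ to precision $1/4$, for all listed pairs;
- all ratios $\psi_i/\psi_j$ to precision $\theta/m$.

Then $|Z_1|\lesssim m^4\theta^{-2}+N^5\lesssim N^{40}$. Let $\mathcal G$ consist of the rings of $\mathcal H(Z_1)$ that meet $X$. For $G,G'\in\mathcal G$, Step 2 shows that either $(G\times G')\cap X^2\subset\mathcal N$, or $G\times G'$ lies in a listed rectangle $S^{\rm out}\times S^{\rm in}$ or its transpose.

Fix a point in each $G$. Among the indices $j$ with $G\subset S_j$, choose $j(G)$ maximizing $|\psi_j|$ at that point, and put $\psi_G=\psi_{j(G)}$. If there is no such index, put $\psi_G=1$. Let $P_G$ denote restriction to $G$ followed by the projection onto $\psi_G^\perp$ in $L^2(G)$.

If $G\subset S_i$, then $\psi_i/\psi_G$ varies by at most $\theta/m$ on $G$. So $\|P_G\phi_i\|\le(\theta/m)\|1_G\phi_{j(G)}\|$. By bounded overlap,
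$$\sum_{G\subset S_i}\|P_G\phi_i\|^2\le\frac{\theta^2}{m^2}\sum_j\sum_G\|1_G\phi_j\|^2\lesssim\frac{\theta^2}m.\tag{9}$$
It follows that
$$\sum_{G,G'\in\mathcal G}\|(P_G\otimes P_{G'})K\|_2^2\lesssim\theta^2.\tag{10}$$
Indeed, the pairs inside $\mathcal N$ are controlled by (7) and bounded overlap. Assign each remaining pair to one rectangle, using the symmetry of $K$ for transposes. The errors $K-K'$ contribute $O(\theta^2)$ in total. By (8) and (9), the kernels $K'$ contribute $O(\theta^2/m)$ for each rectangle.

*Step 4: conclusion.* Regard $\big((P_G\otimes P_{G'})F\big)_{G,G'}$ as a single kernel on the disjoint union of the sets $G\cap X$. It has rank at most $N$, and by (10) its $S_2$ norm is $O(\theta)$. Apply (2) to it. For $M_G=(P_G\otimes P_G)K$ we obtain
$$|M_G|\le g_G\otimes g_G+|E_G|,\qquad\sum_G\|g_G\|^2\lesssim\sqrt N\,\theta,\qquad\|E_G\|_2\le\kappa^2.$$
Since $|\mathcal G|\kappa^2\lesssim\theta$, this gives $\sum_G\|M_G\|_2\lesssim\sqrt N\theta$. Also
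$$\sum_G\|K\|_{G\times G}\le\sum_G(\nu(G)+\kappa^2)\lesssim\sqrt N.$$

Apply Lemma 5 on each $G$, with $\psi_G$ and $\varepsilon=1/N$. We get sets $Z_G$ and functions $h_G$ with
$$\sum_G|Z_G|\lesssim N^{44},\qquad\sum_G\|h_G\|^2\lesssim N^{-1/2}.$$
The measure $\nu'=\sum_G(h_G^2+g_G^2)\mu|_G$ has mass $O(N^{-1/2})$. Lemma 1(b) gives $O(N^{-1/2}\kappa^{-1})$ points such that rings avoiding them have $\nu'$-mass at most $\kappa/2$.

Let $Z$ consist of these points, $Z_1'$, and all the $Z_G$. It has the required size. A $Z$-free ring $A$ that meets $X$ lies in some $G$. Lemma 5 then gives a Möbius kernel $L$ with $\|K-L\|_{A\times A}\le\nu'(A)+\kappa^2\le\kappa$. ∎

## 5. The lower bound in Theorem B

Normalize $\|K\|_2=1$. Since $\|K\|_2\le\|K\|_1$, it remains to prove $\mathcal E(K,\mu)\lesssim\|K\|_1$.

**Proposition 7.** *For a suitable absolute constant $\kappa$, there is a tower for $K$ such that:*

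- *every $D_H$ is a Möbius kernel;*
- *for $H\in\mathcal H_k$, the pole of $D_H$, if any, belongs to $Z_{k+1}$;*
- $\sum_kt_k(|Z_k|+1)\lesssim\|K\|_1$.

*Proof.* Let $\kappa=N^{-50}$ and $J=\lceil5\log_2(1/\kappa)\rceil$. Until $N$ is chosen, implicit constants are independent of $N$. Let $s_i$ be the singular values of $K$, and put
$$m_k=\sum_i\min(1,s_i^2/t_k^2).$$
We construct the tower together with numbers $n_k\ge|Z_k|+1$ satisfying $n_0=1$ and $n_{k+1}\ge2n_k$. Suppose levels $0,\dots,k$ have been constructed.

*Step 1: a common approximating space.* Let $W\subset L^2(\mu)$ be spanned by the rows of the following kernels.

- The truncation of $K$ to its singular values greater than $t_k$. It has rank at most $m_k$ and $S_2$ error at most $\sqrt{m_k}\,t_k$.
- For $1\le i\le k$ and $H\in\mathcal H_i$, the approximant of $\Delta_H$ given by (4) with $j=J(k-i+1)$. Its error is at most $\kappa^{4(k-i+1)}t_k$.

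Since the $n_i$ grow geometrically, $\dim W\lesssim m_k+Jn_k$. For $H\in\mathcal H_k$, put
$$\eta_H^2=\int_H\operatorname{dist}(T_H(x,\cdot),W)^2\,d\mu(x).$$
Use (5), Minkowski's inequality and the bounded overlap of $\mathcal H_k$. They give
$$\Big(\sum_H\eta_H^2\Big)^{1/2}\lesssim t_k\Big(\sqrt{m_k}+\sum_{i=1}^k\sqrt{n_i}\,\kappa^{4(k-i+1)}\Big).$$
Hence $\sum_H\eta_H^2\lesssim t_k^2(m_k+\kappa^8n_k)$.

*Step 2: localization.* Let $\Pi$ be the orthogonal projection onto $W$, and let $\Pi_H$ be its compression to $L^2(2H)$. Let $W_H$ be the spectral subspace of $\Pi_H$ for $[1/2,1]$, and put $d_H=\dim W_H$. Then
$$\sum_Hd_H\le2\sum_H\operatorname{tr}\Pi_H\le2C_0\dim W.$$
For $v\in L^2(2H)$,
$$\operatorname{dist}(v,W)^2=\langle(1-\Pi_H)v,v\rangle\ge\tfrac12\operatorname{dist}(v,W_H)^2.$$
Let $Q_H$ be the restriction of $K_H/t_k$ to $H\times H$. It is a Loewner kernel of $S_2$ norm at most $1$. Applying the last inequality to the rows of $T_H$, we obtain
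$$\sum_Hd_H\lesssim m_k+Jn_k,\qquad\sum_He_{d_H}(Q_H)^2\lesssim m_k+\kappa^8n_k.\tag{11}$$

*Step 3: refinement.* For each $H\in\mathcal H_k$ we choose a set $Z_H$ such that, on every $Z_H$-free ring inside $H$, the kernel $Q_H$ is within $\kappa$ of a Möbius kernel. The zero kernel is allowed.

1. Suppose $e_{d_H}(Q_H)>\kappa^2$. Apply Lemma 1(b), with $\tau=\kappa^2$, to a marginal of $|Q_H|^2\mu\otimes\mu$, and use the zero kernel. This costs $O(\kappa^{-2})$ points. By (11), the total for this case is $O(\kappa^{-6}m_k+n_k)$.
2. Suppose $e_{d_H}(Q_H)\le\kappa^2$ and $d_H>N$. The best approximant of rank $d_H$ has trace norm at most $\sqrt{d_H}$. Apply (2) to it, then Lemma 1(b) with $\tau=\kappa/2$, and use the zero kernel. Since $\sqrt{d_H}\le d_HN^{-1/2}$, the total is $O\big((m_k+Jn_k)N^{-1/2}\kappa^{-1}\big)$.
3. Suppose $e_{d_H}(Q_H)\le\kappa^2$ and $d_H\le N$. Apply Proposition 6. The total is $O(n_kN^{-1/2}\kappa^{-1})$.

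Let $Z_{k+1}$ consist of $Z_k'$, all the $Z_H$, and the poles of the kernels $D_H$ at level $k$. For $G\in\mathcal H_{k+1}$ with parent $H$, the ring $2G\subset H$ is $Z_H$-free. So there is a Möbius kernel $D_G$ such that $K_G=K_H-D_G$ has norm at most $t_{k+1}$ on $2G\times2G$. This defines level $k+1$. For an absolute constant $C_1$,
$$|Z_{k+1}|+1\le C_1\big(JN^{-1/2}\kappa^{-1}n_k+\kappa^{-6}m_k\big).$$

Since $J=O(\log N)$, we can fix an absolute $N$ with $C_1JN^{-1/2}\le1/2$. Put $n_{k+1}=n_k/(2\kappa)+C_1\kappa^{-6}m_k$. Then
$$t_{k+1}n_{k+1}=\tfrac12t_kn_k+C_1\kappa^{-5}t_km_k.$$
Finally,
$$\sum_kt_km_k=\sum_i\sum_k\min(t_k,s_i^2/t_k)\lesssim\|K\|_1.$$
Thus $\sum_kt_kn_k\lesssim1+\|K\|_1\lesssim\|K\|_1$. ∎

It remains to replace a sum of Möbius kernels by a single Joukowski kernel.

Write $D_H=\psi_H\otimes\psi_H$ and $\nu_H=|\psi_H|^2\mu|_H$. At level $k$ we have $\nu_H(X)\le2t_{k-1}$, so $\sum_H\nu_H(X)\lesssim\|K\|_1$.

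The *hole* of an annulus is the closed disc $\{|z-a|\le r\}$; a disc has no hole. If $\psi_H$ is nonconstant, let $b_H$ be its pole. If some strict ancestor of $H$ has its pole in the hole of $H$, let $b_H^*$ be the pole of the oldest such ancestor. Otherwise put $b_H^*=b_H$.

For a dyadic square $I$ of side $\ell$, with concentric triple $3I$, define
$$\omega(I)=\sum_H\int_{3I\cap\{|x-b_H|\ge\ell/2\}}\frac{\ell\,d\nu_H(x)}{|x-b_H|}+\sum_{\substack{H:\ b_H\in3I\\|b_H-b_H^*|\le\ell}}\frac{|b_H-b_H^*|}{\ell}\,\nu_H(X).$$
The sums run over all levels and all $H$ with nonconstant $\psi_H$. Each point lies in $O(1)$ squares $3I$ of each size. Summing geometric series gives
$$\sum_I\omega(I)\lesssim\sum_H\nu_H(X)\lesssim\|K\|_1.\tag{12}$$
Let $I(a,\rho)$ be the dyadic square containing $a$ with side in $[\rho,2\rho)$.

**Claim.** *If $A$ has centre $a$ and radii $r,R$, and $2A$ is $Z_{k+1}$-free, then*
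$$\delta(A)\le t_k+C\omega(I(a,R))+C\omega(I(a,r)).\tag{13}$$
*A term is omitted if its radius is absent, zero or infinite.*

*Proof.* There is a chain $2A\subset H_k\subset\dots\subset H_0$. On $A\times A$,
$$K=K_{H_k}+\sum_{j=1}^kD_{H_j}.$$
The first term has norm at most $t_k$, and constant kernels $D_{H_j}$ need no approximation. For the other terms write $\psi_j,b_j,\nu_j$. None of the poles $b_j$ lies in $2A$.

Suppose $|b_j-a|\ge2R$. For $x\in A$ we have $|x-b_j|\ge R$, $|x-b_j|\asymp|a-b_j|$, and
$$|\psi_j(x)-\psi_j(a)|\le\frac R{|a-b_j|}\,|\psi_j(x)|.$$
Replacing $D_{H_j}$ by the constant $\psi_j(a)^2$ therefore costs $O(R\,\nu_j(A)/|a-b_j|)$. These errors sum to $O(\omega(I(a,R)))$.

The remaining poles satisfy $|b_j-a|\le r/2$. Let $i$ be the least such index, and put $b=b_i$. For any other such index $j$, we have $b=b_{H_j}^*$. To see this, note that $b\in Z_j$, so $b\notin H_j$. Also $b$ lies in the convex hull of $A\subset H_j$. Hence $b$ lies in the hole of $H_j$. That hole is connected and misses $A$, so it lies in the hole of $A$. By the choice of $i$, it contains no older pole.

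If $r=0$, all these poles coincide. Otherwise, moving the pole of $\psi_j$ from $b_j$ to $b$ changes $\psi_j$ on $A$ by a relative error at most $2|b_j-b|/r\le2$. This changes $D_{H_j}$ by $O(|b_j-b|\,\nu_j(X)/r)$. These errors sum to $O(\omega(I(a,r)))$. After the replacements, the sum is a Joukowski kernel. ∎

Now take $\mathcal P(2t_k)$ rings with pairwise disjoint doubles and $\delta>2t_k$. At most $|Z_{k+1}|$ of the doubles meet $Z_{k+1}$. By (13), each of the other rings has an associated square $I$ with $\omega(I)>ct_k$. A given square $I$ is associated with $O(1)$ of these rings, because each of their doubles occupies area $\gtrsim\ell^2$ within distance $O(\ell)$ of $I$. Hence
$$\mathcal P(2t_k)\le|Z_{k+1}|+C\,\#\{I:\omega(I)>ct_k\}.$$
Since $\mathcal P$ is nonincreasing and vanishes on $[1,\infty)$, Proposition 7 and (12) give
$$\mathcal E(K,\mu)\lesssim\sum_kt_k\mathcal P(2t_k)\lesssim\|K\|_1.$$
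This completes the proof of Theorem B. ∎

## 6. Proof of Theorem C

Rescale so that $K=f^{[1]}$ satisfies $|K|\le1$, and fix a probability measure $\mu$. By (1) and Theorem B, part 1 follows once we prove
$$\|\Phi\circ K\|_1\le C_\Phi\big(1+\mathcal E(K,\mu)\big).\tag{14}$$

Call a kernel *tame* if it equals $p_1\otimes q_1+p_2\otimes q_2$ with all four factors bounded by $6$. A fixed smooth function of boundedly many tame kernels has bounded Schur norm. Indeed, it is a smooth function of the real and imaginary parts of the factors. Cut it off and expand it in an absolutely convergent Fourier series. Each exponential has the form $u\otimes v$ with $|u|=|v|=1$.

*Step 1: tame approximants.* We show that for every $t>0$ there are $O(\mathcal P(t/2)+1)$ points such that, on each ring avoiding them, $K$ is within $t$ of a tame Joukowski kernel.

Take $Z$ from Lemma 1(a) for $t/2$. On each $H\in\mathcal H(Z)$, choose an approximant $L=\beta+\psi\otimes\psi$ with error at most $t$. Write
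$$L=p\otimes q+q\otimes p,\qquad p,q=(\sqrt\beta\pm i\psi)/\sqrt2.$$
The number $s=\max(1,|p+q|)$ is constant. For each $H$, add to $Z'$ points resolving $sp/2$ and $sq/2$ to precision $1/2$. A ring $A$ avoiding all these points lies in some $H$.

If $|sp|\le4$ somewhere on $A$, then $|sp|\le5$ and $|q/s|\le6$ throughout $A$, so $L$ is tame. The same holds with $p$ and $q$ exchanged.

Otherwise $\min(|p|,|q|)>4/s$ and $\max(|p|,|q|)\ge s/2$ on $A$, so $|pq|\ge2$. With all norms taken over $A$,
$$\|L\|_2^2=2\|p\|^2\|q\|^2+2|\langle p,q\rangle|^2\ge8\mu(A)^2\ge4\|K\|_2^2.$$
Thus $\|K\|_{A\times A}\le\|K-L\|_{A\times A}\le t$, and the zero kernel serves.

*Step 2: the tower.* Build the tower of §3 from the sets in Step 1. All the $L_H$ are then tame, and $\sum_kt_k(|Z_k|+1)\lesssim1+\mathcal E$. Identity (5) holds for $\Phi(K)-\Phi(0)$, with $T_H$ and $\Delta_H$ replaced by
$$T_H^\Phi=(\Phi(K)-\Phi(L_H))1_{H\times2H},$$
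$$\Delta_H^\Phi=(\Phi(K)-\Phi(L_{\hat H}))1_{H\times(2\hat H\setminus2H)}+(\Phi(L_H)-\Phi(L_{\hat H}))1_{H\times2H}.$$
Here $\Phi$ is applied entrywise. Since it is Lipschitz on bounded sets, $\|T_H^\Phi\|_2\le C_\Phi t_k$.

There are smooth functions $\Phi_1,\Phi_2$ with
$$\Phi(u)-\Phi(v)=(u-v)\Phi_1(u,v)+\overline{(u-v)}\,\Phi_2(u,v).$$
Both terms of $\Delta_H$, and their complex conjugates, have trace norm $O(t_{k-1})$. The kernels $\Phi_i(L_H,L_{\hat H})$ have bounded Schur norm. To get the same for $\Phi_i(K,L_{\hat H})$, we express $K$ through tame kernels on each of the two separated blocks.

On the block where $|y-a|\le r/2$, choose a column index $y_0$. Then $K=K'/(1-q)$, where
$$K'=\frac{f(x)-f(y_0)}{x-a}-\frac r{x-a}\cdot\frac{f(y)-f(y_0)}r,\qquad q=\frac r{x-a}\cdot\frac{y-a}r.$$
Both kernels are tame, and $|q|\le1/2$. If $r=0$, the block is a single column and $K$ itself is tame. On the block where $|y-a|\ge2R$, exchange $x$ and $y$ and use $R$ in place of $r$.

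Hence $\|\Delta_H^\Phi\|_1\le C_\Phi t_{k-1}$. The proof of (6) now gives (14).

For part 2, use $(f^{-1})^{[1]}(f(x),f(y))=1/f^{[1]}(x,y)$. Choose $\Phi(\zeta)=1/\zeta$ outside a small disc around $0$.

For part 3, parametrize $\Gamma$ by $x+if(x)$. Off the diagonal, the divided difference of $\bar z$ is
$$U=\frac{1-if^{[1]}}{1+if^{[1]}}.$$
Since $f^{[1]}$ is real and bounded, $U$ stays away from $-1$. So each of $U$ and $f^{[1]}$ is a smooth function of the other. Apply part 1 in both directions. ∎

## 7. Proof of Theorem D

On the Cantor set of points $x=\sum_{k\ge1}\epsilon_k10^{-k}$, with $\epsilon_k\in\{0,1\}$, define
$$f(x)=\sum_{k\text{ even}}\epsilon_k10^{-k}.$$
If $x$ and $y$ first differ in digit $k$, then
$$|f^{[1]}(x,y)-1_{\{k\text{ even}\}}|\le\frac{1/9}{8/9}=\frac18.$$
So $f$ is Lipschitz, and we extend it to a bounded real Lipschitz function on $\mathbb R$. Let $K=f^{[1]}$ with zero diagonal. For $m\ge4$, let $\mu$ be the uniform probability measure on the $2^m$ points whose digits vanish after position $m$.

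Fix an even $k\le m-2$. Prescribing the first $k-1$ digits gives $2^{k-1}$ cylinders. They lie in discs of radius $10^{-k}$ with pairwise disjoint doubles. In one cylinder, take the rows whose next three digits are $000,010,100$, and the columns whose next three digits are $001,011,101$. Each group has mass $w=2^{-k-2}$. On these blocks, $K$ differs entrywise by at most $1/8$ from
$$\begin{pmatrix}1&0&1\\0&1&1\\1&1&1\end{pmatrix},$$
whose least singular value is $\sqrt2-1>3/8$. Joukowski kernels have rank at most two, so each disc has $\delta\ge(\sqrt2-1-3/8)w$. Thus $\sigma_{2^{k-1}}\gtrsim2^{-k}$, and $\mathcal E(K,\mu)\gtrsim m$.

By Theorem B and (1), there is a matrix $V$ with $\|V\|\le1$ whose entrywise product $W=(K(x,y)V(x,y))$ satisfies $\|W\|\gtrsim m$. At the cost of an absolute constant, we may take $V$ Hermitian with zero diagonal.

Let $A=\operatorname{diag}(x)$, and put $Y(x,y)=V(x,y)/(y-x)$ with zero diagonal. Then $Y$ is skew-Hermitian, and
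$$[Y,A]=V,\qquad[Y,f(A)]=W,\qquad\|Y\|\le\|Y\|_2\le20^m.$$
For $s\le20^{-m}/2$, put $B=e^{sY}Ae^{-sY}$. Then $\|B-A\|\le s$, and Taylor's formula gives
$$\|f(B)-f(A)\|\ge s\|W\|-s^2\|Y\|\|W\|\ge\tfrac s2\|W\|\gtrsim sm.$$
Given a small $s$, take the largest admissible $m$. Then $m\asymp\log(1/s)$. ∎
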